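\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=*}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\simq}{\sim_{\Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\divi}{div}
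\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\lct}{lct}
\title[Complements and boundedness for threefolds]{Complements and boundedness for threefolds of Fano type in characteristic greater than five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove boundedness of complements for threefolds of Fano type, and the Borisov--Alexeev--Borisov conjecture for threefolds, over algebraically closed fields of every characteristic $p>5$. The index of the complement depends only on the set of coefficients, which may be any closed set of rational numbers with the descending chain condition. The $\eps$-log canonical weak log Fano threefolds are fibres of one projective family of finite type over $\Z[1/30]$. Earlier theorems required $p$ to exceed an unspecified threshold, which for complements depended on the coefficients.
\end{abstract}
\maketitle
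\tableofcontents

\section{Introduction}

Let $\Gamma\subset\PP^1\times\PP^1$ be the curve $y^p=x$ in characteristic $p>2$, and give it coefficient $2/p$. The resulting pair is Kawamata log terminal (klt), and its log canonical divisor is pulled back from the $x$-line. Yet every fibre has log canonical threshold $1-1/p$, so the canonical bundle formula has no discriminant divisor. Differentiation suffers in the same way, since the equation of a moving divisor can have zero derivative in the parameter. The known boundedness theorems for singular Fano threefolds avoid both phenomena by taking $p$ large. Is that assumption necessary? We show that $p>5$ is enough.

\subsection{Main results}
The ground field $k$ is algebraically closed of characteristic $p>5$, and all constants are independent of $k$ and $p$. A normal projective variety $X$ is \emph{of Fano type} if $-(K_X+\Theta)$ is ample for some klt pair $(X,\Theta)$.

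A \emph{completion} of a pair $(X,B)$ is a rational divisor $\Omega\ge B$ with $K_X+\Omega\simq0$, with no condition on its singularities. It is an \emph{$n$-completion} if $n(K_X+\Omega)$ is principal, and an \emph{$n$-complement} if in addition $(X,\Omega)$ is log canonical (lc). Thus our complements are always monotonic. The pair is \emph{exceptional} if all its completions are klt. We write DCC for the descending chain condition.

\begin{theorem}[Boundedness of complements]\label{th:comp}
Let $I\subset[0,1]\cap\Q$ be a DCC set which is closed in $\R$. There is an integer $n(I)>0$ with the following property in every characteristic $p>5$. Let $(X,B)$ be a projective lc threefold pair such that $X$ is of Fano type, $\coeff B\subset I$ and $-(K_X+B)$ is nef. Then $(X,B)$ has an $n(I)$-complement, which is klt if $(X,B)$ is exceptional.
\end{theorem}

For a finite set $R\subset[0,1]\cap\Q$, the hyperstandard set
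\[
 \Phi(R)=\{0,1\}\cup\{1-r/m\mid r\in R,\ m\in\Z_{>0}\}
\]
is an admissible choice of $I$.

\begin{theorem}[Boundedness of weak log Fano threefolds]\label{th:bab}
For each $0<\eps\le1$ there is a projective morphism $\mathcal X_\eps\to S_\eps$, with $S_\eps$ of finite type over $\Z[1/30]$, having the following property. Let $(X,C)$ be a projective $\eps$-lc threefold pair in characteristic $p>5$, with $C$ an effective real divisor and $-(K_X+C)$ nef and big. Then $X$ is the fibre over a $k$-point of $S_\eps$.
\end{theorem}

Both theorems rest on one numerical estimate.

\begin{theorem}[Volume in the first birational degree]\label{th:volume}
For each $0<\eps\le1$ there is a constant $U(\eps)$ with the following property. Let $X$ be an $\eps$-lc Fano threefold in characteristic $p>5$, and let $d$ be the least positive integer for which $|-dK_X|$ is birational. Then $d^3(-K_X)^3\le U(\eps)$.
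\end{theorem}

\subsection{Earlier work}
In characteristic zero these results hold in all dimensions by Birkar \cite{Bcomp,Bbab}, with the extension to closed DCC sets due to Filipazzi and Moraga \cite{FM}. For $p>5$, Sato bounded weak Fano threefolds under additional hypotheses on the Gorenstein index, complements and vanishing \cite{Sato}. The closest work is that of Jiang \cite{J}. He proves Theorem~\ref{th:comp} for $I=\Phi(R)$ and $p>p_0(R)$, and Theorem~\ref{th:bab} for $p>P_*$, with neither threshold explicit. He credits boundedness and the exceptional weak Fano case, in large characteristic, to Liu \cite{Liu}. We replace both thresholds by five.

We rely on those parts of \cite{J} and \cite{Fib} which hold for all $p>5$. They are stated in Subsection~\ref{s:inputs} and in the proofs of Proposition~\ref{pr:plt} and Lemma~\ref{lem:index}. The main theorems of \cite{J} are not used. We prove nothing for $p\le5$, where the vanishing theorem for log del Pezzo surfaces behind these inputs fails \cite{ABL}. Nor do we lower the threshold in the vanishing theorem \cite[Theorem~1.3]{J}.

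Several ideas come from elsewhere. Differentiating sections at a general point goes back to \cite{EKL}, and the use of connectedness to bound Fano varieties to \cite{McK}. Our treatment of covering curves and of base curves of pencils adapts \cite[Proposition~5.8, Lemma~5.13 and Theorem~5.16]{J}. Testing a small divisor on a bounded model of a fibre is Birkar's method \cite[Section~4]{Bcomp}, and the degree estimate it needs is modelled on \cite[Lemma~3.2]{HMX}. Ultraproducts are used for uniform bounds as in \cite{vdDS}.

\paragraph{\textbf{Outline of the proofs}}
Put $M=-dK_X$ and suppose $M^3$ is large. Consider the sections of multiples of $M$ with a fixed normalized order $t$ at a very general point. A comparison of volumes shows that a fixed prime $S$ has normalized coefficient below one unless $M^2S\le t^3$. Such small coefficients can be removed by Hasse derivatives in any characteristic. This replaces the step of \cite[Theorem~5.16]{J} which needs large $p$, and leads to a pencil of bounded degree against $M$ (Proposition~\ref{pr:curves}). The generic surface of this pencil has a bounded regular model over its imperfect field of definition (Section~\ref{s:models}). Together with connectedness, this forces it to be an $\eps$-lc del Pezzo surface when $d$ is large. That bounds $d$ and proves Theorem~\ref{th:volume}.

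We deduce Theorem~\ref{th:bab} before Theorem~\ref{th:comp}, using only the complements of Section~\ref{s:nonlc}. Boundedness then handles exceptional pairs and reduces $I$ to a finite set. In the remaining case every completion is lc, so any section of bounded degree is a complement. Section~\ref{s:lc} obtains one as the norm of a section on a boundary surface. No canonical bundle formula for threefolds is needed.

\section{Preliminaries}
Varieties are normal and projective, and divisors have rational coefficients, unless we say otherwise. We write $A_{X,B}(E)$ for log discrepancies and put $N=-(K_X+B)$.

\subsection{Completions, birational models and connectedness}
We use the threefold minimal model program (MMP), the cone theorem with length bound six, dlt modifications and extraction of divisors \cite{Bpos,BW,Wlc}. On a threefold of Fano type nef $\Q$-Cartier divisors are semiample. If it is $\Q$-factorial, every divisor has a terminating MMP through varieties of Fano type \cite[Subsections~2.1 and~3.1]{J}. A semiample divisor has an effective representative whose addition preserves log canonicity \cite[Theorem~1]{Tan}. Hence an lc pair with $X$ of Fano type and $N$ nef has an lc completion. A model extracting only divisors of log discrepancy less than one for such a pair is of Fano type. To see this, average the crepant boundary with the crepant pullback of a log Fano boundary, giving the latter small weight.

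We say that $(W,B_W)$ \emph{dominates} $(X,B)$ if $v^*(K_W+B_W)\ge u^*(K_X+B)$ on a common resolution with maps $u,v$. The function defining an $n$-completion on $W$ then defines a crepant $n$-completion on $X$. In particular $n$-complements pass from $W$ to $X$. Crepant models, larger boundaries and the steps of an $N$-MMP all give dominating pairs.

On a regular variety, an effective divisor of multiplicity less than one at every point is klt. A class of threefolds is \emph{bounded} if its members are geometric fibres of one projective morphism over a scheme of finite type over $\Z[1/30]$.

The following form of the connectedness principle is standard; compare \cite[Section~3]{FW}.

\begin{lemma}\label{lem:conn}
Let $X$ be a threefold and $\Delta\ge0$, with $K_X+\Delta$ $\Q$-Cartier. For a birational morphism $\pi:Y\to X$ let $\cN_Y$ be the union of the centres on $Y$ of the divisors $E$ with $A_{X,\Delta}(E)\le0$. Then $\cN_Y\to X$ has connected fibres. If $-(K_X+\Delta)$ is ample, then $\cN_Y$ is connected.
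\end{lemma}
\begin{proof}
By \cite[Theorem~1.2]{NT}, the non-klt locus of an effective threefold pair has connected fibres under a contraction for which the negative log divisor is relatively nef and big. Thus the second assertion follows from the first. For the first we may take $Y$ to be a log resolution. Write its crepant boundary as $\Gamma+F-E$, where $\Gamma$ is its truncation to $[0,1]$ and $E,F\ge0$ have no common component. Run the $(K_Y+\Gamma)$-MMP over $X$. Each $(Y_i,\Gamma_i)$ is dlt and $\Supp F_i\subset\floor{\Gamma_i}$, so $\cN_{Y_i}=\floor{\Gamma_i}$. On the output $E-F$ is nef over $X$, so $E=0$ by negativity, and the cited theorem gives the assertion there. For the contraction $Y_i\to Z_i$ of any step, the same theorem shows that $\cN_{Y_i}\to\cN_{Z_i}$ has connected fibres. Since $\cN_{Z_i}$ is also the image of $\cN_{Y_{i+1}}$, we conclude by descending induction.
\end{proof}

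\subsection{Results valid in every characteristic greater than five}\label{s:inputs}
The first group concerns linear systems.

\begin{theorem}\label{in:sections}
\leavevmode
\begin{enumerate}
\item \cite[Lemma~4.1]{J} Let $D$ be an integral Weil divisor on a threefold $X$. If $D-K_X$ is ample with Seshadri constant greater than six at a smooth point, then $|D|$ is birational.
\item \cite[Lemma~5.9]{J} Let $L=-K_X$ and let $|dL|$ be birational. There are separating coordinates $t_1,t_2,t_3$ and a nonzero $u\in H^0(X,(7d-1)L)$ such that, for $K_X=\divi(dt_1\wedge dt_2\wedge dt_3)$, each Hasse derivative $\partial$ of order $a$ satisfies $u^{2a}\partial H^0(X,jL)\subset H^0(X,(j+(14d-2)a)L)$.
\item \cite[Theorem~5.5]{J} If the volumes of $\eps$-lc Fano threefolds are unbounded, then so are those of the $\Q$-factorial $e$-lc Fano threefolds of Picard number one, for some $e>0$.
\item \cite[Proposition~5.8]{J} On a threefold of the latter class, a prime divisor $S\equiv-sK_X$ with $h^0(X,S)\ge2$ has $s\ge s_0(e)>0$.
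\end{enumerate}
\end{theorem}

The second group produces families.

\begin{theorem}\label{in:families}
Fix positive $\eps,U$ and a positive integer $n$.
\begin{enumerate}
\item \cite[Theorem~4.12]{J} The threefolds of Fano type with an $\eps$-lc boundary $\Omega\simq-K_X$ such that $\vol(K_X+\Supp\Omega)\le U$ are bounded.
\item \cite[Theorem~4.17]{J} The $\eps$-lc Fano threefolds with an $n$-complement and a birational system $|-bK_X|$ such that $b^3(-K_X)^3\le U$ are bounded.
\item \cite[Theorem~7.2 and Lemma~4.11]{J} If the $\eps$-lc Fano threefolds are bounded, so are the threefolds of Theorem~\ref{th:bab}, by a family all of whose geometric fibres are of Fano type.
\item \cite[Lemma~4.9]{J} Take a family of threefolds with marked primes of fixed rational coefficients, and select klt fibres of positive characteristic. After stratification and finite covers, a fixed multiple of the log canonical divisor of the selected fibres is the restriction of a line bundle on the family.
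\end{enumerate}
\end{theorem}

In \cite{J} these statements are proved both in large characteristic and at each fixed prime above the bound for Cartier descent in \cite[Corollary~4.4]{Bern}. That bound is the threshold for Kawamata--Viehweg vanishing on log del Pezzo surfaces. It equals five by \cite[Theorem~1.1 and Corollary~1.5]{ABL}; see also \cite[Section~2]{KT}. A finite disjoint union of families gives the form above.

\begin{theorem}\label{in:acc}
For a DCC set $I\subset[0,1]\cap\Q$ there are $\eta_0,e>0$ such that the following hold whenever $\coeff\Theta\subset I$ and $0<u<\eta_0$ is rational.
\begin{enumerate}
\item \cite[Lemma~3.22]{J} If $X$ is a $\Q$-factorial klt threefold and $(X,(1-u)\Theta)$ is lc, then $(X,\Theta)$ is lc.
\item \cite[Lemma~3.22]{J} If $(G,\Theta)$ is an lc curve or surface over any field of characteristic $p>5$ and $K_G+(1-u)\Theta\equiv0$, then $\Theta=0$.
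\item \cite[Theorem~4.7]{J} If $(X,\Theta)$ is an exceptional threefold pair with $X$ of Fano type and $-(K_X+\Theta)$ nef, then all its completions are $e$-lc.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{in:low}
Fix $\eps>0$ and a finite set $R\subset[0,1]\cap\Q$.
\begin{enumerate}
\item \cite[Section~5]{BM} There are $\iota(\eps),v(\eps)$ such that $\iota K_G$ is Cartier and $K_G^2\le v$ for every $\eps$-lc del Pezzo surface $G$ over a field $K=H^0(G,\cO_G)$ of characteristic $p>5$.
\item \cite[Corollary~3.26]{Fib} An lc pair on a surface of Fano type, with coefficients in $\Phi(R)$ and nef negative log divisor, has a complement of index depending only on $R$.
\item \cite[Theorem~1.2]{Fib} The same holds near each fibre for an lc threefold pair which is of Fano type, with nef negative log divisor, over a curve or a surface.
\end{enumerate}
\end{theorem}

\section{Complements from a non-lc completion}\label{s:nonlc}
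A non-lc completion produces a coefficient-one surface from which a complement can be lifted. The lifting argument of \cite[Section~3]{J} assumes that $N$ is big. We first note that much less is needed.

\begin{proposition}\label{pr:plt}
Fix a finite set $J\subset[0,1]\cap\Q$. Let $(X,B)$ be a $\Q$-factorial lc threefold pair with $\coeff B\subset J$ and $N$ nef. Let $\Gamma$ be a plt boundary with prime floor $S\subset\floor B$ and $-(K_X+\Gamma)$ ample. If $N-\delta S$ is $\Q$-linearly effective for some $\delta>0$, then $(X,B)$ has a complement of index depending only on $J$.
\end{proposition}
\begin{proof}
For big $N$ and $p>5$ this is proved in \cite{J} in three steps. First, for $D=nN$ integral, Proposition~3.26 there constructs a $-S$-MMP ending in a Mori fibre space. Its contractions occur at parameters $0\le r_1\le\dots\le r_*$ with $r_*>0$. At parameter $r$ the divisor $D-rS$ is nef and descends. The transforms of $S$ are log del Pezzo surfaces and are the floors of crepant plt completions with big residual part. Second, Theorem~3.27, Proposition~3.29, Corollary~3.33, Lemma~3.34 and Proposition~3.37 deduce $H^1(X,\cO_X(D-S))=0$ from the conclusions of Proposition~3.26 alone. Third, Corollary~3.38 uses this vanishing to lift an $n(J)$-complement from $S$.

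Bigness enters at one point of the first step. The program begins with the $-S$-MMP over the image $V$ of the semiample divisor $D$, and this must end with $-S$ nef over $V$. Our hypothesis gives the same conclusion, because $-\delta S\sim_{\Q,V}N-\delta S$ is effective over $V$. On that output $D-\delta'S$ is nef for small $\delta'>0$, since the cone of curves is polyhedral. The rest of the program is run with scaling of the semiample divisor $D$ and is unchanged. Its parameters are at least $\delta'$, so $r_*>0$.
\end{proof}

The next lemma is a variant of \cite[Proposition~3.21]{J}.

\begin{lemma}\label{lem:extract}
Let $(X,B)$ be an lc threefold pair with $X$ of Fano type and $N$ nef, and let $B+P$ be a non-klt completion. Then $(X,B)$ is dominated by a $\Q$-factorial lc pair $(W,B_W)$ with $W$ of Fano type, $N_W$ nef, $\coeff B_W\subset\coeff B\cup\{1\}$ and $\floor{B_W}\ne0$. If $B+P$ is not lc, some effective representative of $N_W$ contains a component of $\floor{B_W}$.
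\end{lemma}
\begin{proof}
We may assume $X$ is $\Q$-factorial. Let $t\in[0,1]$ be maximal with $(X,B+tP)$ lc. This pair has an lc place $E$, which we choose with $\ord_EP>0$ if $t<1$. Let $h:Y\to X$ extract only $E$, or be the identity if $E$ lies on $X$. Let $\Omega$ be the crepant transform of $B+tP$. Let $\Theta\le\Omega$ have coefficient one on $E$ and agree with $B$ elsewhere. Then $(Y,\Theta)$ dominates $(X,B)$.

Choose an lc completion $\Omega+Q$. The effective divisor $\Omega-\Theta+Q\simq-(K_Y+\Theta)$ does not contain $E$. Its MMP therefore ends in a nef model $(W,B_W)$ on which $E$ survives. The lc completion stays crepant, so $(W,B_W)$ is lc. For the last assertion, push forward the representative $\Omega-\Theta+(1-t)h^*P$.
\end{proof}

\begin{theorem}\label{th:nonlc}
Fix a finite set $J\subset[0,1]\cap\Q$. Let $(X,B)$ be an lc threefold pair with $X$ of Fano type, $\coeff B\subset J$ and $N$ nef. If some completion is not lc, then $(X,B)$ has a complement of index depending only on $J$.
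\end{theorem}
\begin{proof}
Add $1$ to $J$. By Lemma~\ref{lem:extract} we may assume that $X$ is $\Q$-factorial and that an effective $P\simq N$ contains a component of $\floor B$. Take a klt boundary $C$ with $A=-(K_X+C)$ ample. For small rational $s>0$ put
\[
 B_s=(1-s)B+sC,\qquad u=\lct(X,B_s;P),\qquad B'=B_s+uP .
\]
Testing the given floor component shows that $u\to0$ as $s\to0$. Hence $-(K_X+B')\simq(1-s-u)N+sA$ is ample. On a fixed log resolution of $B+C+P$, the crepant boundary of $B'$ tends to that of $B$. So every lc place of $B'$ is an lc place of $B$. It has positive order on $P$, because $(X,B_s)$ is klt.

Apply \cite[Proposition~3.25]{J} to the non-klt lc log Fano pair $(X,B')$. It gives a $\Q$-factorial model $h:Y\to X$ extracting only lc places of $B'$, and a plt log Fano boundary on $Y$ whose floor is one such place $S$. The crepant transform of $B$ has coefficients in $J$ and contains $S$ in its floor. Since $h^*P$ contains $S$, Proposition~\ref{pr:plt} applies.
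\end{proof}

\section{Bounded models of generic fibres}\label{s:models}
A discrepancy bound passes to the generic fibre of a pencil, but need not pass to its closed or geometric fibres. We therefore bound resolutions over the function field itself.

\begin{lemma}\label{lem:res}
For each $\delta$ there is an integer $c$ with the following property. Let $(K,r)$ be either $(k,3)$ or $(k(Z),2)$ for a curve $Z$. Let $V\subset\PP^{r+1}_K$ be an integral hypersurface and $D\subsetneq V$ a hypersurface section, both given by forms of degree at most $\delta$. Then there are a birational morphism $\mu:\bar V\to V$ with $\bar V$ regular, a reduced simple normal crossings (SNC) divisor $\bar\Sigma$ and a very ample divisor $A$ on $\bar V$ such that $\mu$ embeds $\bar V\setminus\bar\Sigma$ as an open subset of $V\setminus D$, and $\mu^*\cO(c)(-A)$ has a nonzero section.
\end{lemma}
\begin{proof}
Suppose $c=i$ fails for $(K_i,V_i,D_i)$, with $r$ fixed. Let $K$ be a nonprincipal ultraproduct of the $K_i$. By \L o\'s's theorem the forms define an integral hypersurface $V$ and a section $D\subsetneq V$ over $K$. The required data exist for $(V,D)$ with some $c$, by resolution of singularities \cite{Lip,CP} and bigness of $\mu^*\cO(1)$. They are defined over a finitely generated ring $R\subset K$. This inclusion is the ultraproduct of homomorphisms $R\to K_i$, defined for almost all $i$. After inverting an element of $R$, on every fibre the strata of $\bar\Sigma$ have the expected dimension, the complement of $\bar\Sigma$ is dense, and all assertions except regularity hold.

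It remains to show that $\bar V$ and the strata stay regular over almost all $K_i$. If $r=3$ or $K$ has characteristic zero, they are smooth, and smoothness spreads out. Otherwise almost all $K_i$ have the same characteristic $p$. Write $K_i=K_i^p(t_i)$. Then $t=(t_i)$ is a $p$-basis of $K$, and $\partial/\partial t$ is the ultraproduct of the $\partial/\partial t_i$. We apply Zariski's Jacobian criterion \cite[Theorem~30.5]{Mat}. It says that a subscheme of codimension $e$ in affine space is regular exactly when it is locally cut out by $e$ equations whose derivatives in the coordinates and in $t$ have an invertible $e\times e$ minor. On a finite open cover this amounts to finitely many identities among the coefficients and their derivatives. They hold over almost all $K_i$. Thus $c$ works for almost all $i$, a contradiction.
\end{proof}

\begin{proposition}\label{pr:small}
For $\delta>0$ and $0<\eps\le1$ there is a rational $\tau\in(0,1]$ with the following property. Let $Y\to Z$ be a contraction from a smooth threefold to a point or a curve, with generic fibre $G$ of dimension $r$. On $Y$ let $\Sigma$ be a reduced SNC divisor, $H$ a free divisor with birational linear system, and $M$ a nef divisor with $M-H$ $\Q$-linearly effective. Assume that on $G$
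\[
 M^r\le\delta,\qquad (K_Y+\Sigma)M^{r-1}\le\delta .
\]
Let $\Lambda\le(1-\eps)\Sigma$ and $0\le T\simq\tau'M$ with $0<\tau'\le\tau$. If $K_Y+\Lambda+T$ is nef, then all log discrepancies of $(G,(\Lambda+T)|_G)$ are at least $\eps/2$.
\end{proposition}
\begin{proof}
All intersection numbers are taken on $G$, over $K=k(Z)$. The fibre is geometrically integral \cite[Lemma~7.2]{Bad}. So $r+2$ general sections of $H$ give a birational morphism from $G$ onto a hypersurface $V\subset\PP^{r+1}_K$ of degree $H^r\le\delta$. Likewise $r+1$ general sections give a separable generically finite morphism to $\PP^r_K$. Its Jacobian shows that $K_G+(r+1)H$ is linearly equivalent to an effective divisor.

\emph{The degree of $\Sigma$.} Let $F$ be the pullback of a very ample divisor on $Z$, and let $Y\to V'$ be the birational contraction given by $H+F$. Run the $(K_Y+\Sigma/2)$-MMP over $V'$. By the bound on lengths of extremal rays, $D_0=K_Y+\Sigma/2+6(H+F)$ becomes nef on the output. On a common resolution the pullback of $D_0$ is thus $P+E$, with $P$ nef and $E\ge0$ exceptional over $V'$. Therefore
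\[
 \tfrac12\Sigma H^{r-1}\le D_0H^{r-1}=PH^{r-1}\le PM^{r-1}\le D_0M^{r-1}\le7\delta .
\]
The divisorial part of the image of $\Sigma|_G$ in $V$ has degree at most $14\delta$. The cone over it from a general point cuts out a hypersurface section $D\subsetneq V$ containing it. Apply Lemma~\ref{lem:res} to $(V,D)$.

\emph{Discrepancies.} Let $a:G'\to G$ and $b:G'\to\bar V$ be a common resolution. Write $K_{G'}+\Lambda'=a^*(K_G+\Lambda)$, and put $\bar\Lambda=b_*\Lambda'$ and $\bar T=b_*a^*T$. The coefficients of $\Lambda'$ are at most $1-\eps$. A prime of $\bar V$ outside $\bar\Sigma$ is a prime of $G$ outside $\Sigma$. Hence $\bar\Lambda\le(1-\eps)\bar\Sigma$. Since $T$, $H$ and $A$ are nef,
\[
 \bar TA^{r-1}\le c^{r-1}TH^{r-1}\le c^2\tau\delta .
\]
Choose $\tau$ so that this is less than $\eps/2$. The multiplicity of $\bar T$ at a closed point is at most its degree, as one sees by cutting with hyperplanes through that point over $\bar K$. So $(\bar V,2\bar T/\eps)$ is klt. Average $\bar\Sigma$, $2\bar T/\eps$ and $0$ with weights $1-\eps$, $\eps/2$ and $\eps/2$. It follows that $(\bar V,\bar\Lambda+\bar T)$ has log discrepancies at least $\eps/2$. Finally, nefness and the negativity lemma give
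\[
 K_{G'}+\Lambda'+a^*T\le b^*(K_{\bar V}+\bar\Lambda+\bar T).\qedhere
\]
\end{proof}

\section{Anticanonical volume in the first birational degree}\label{s:volume}
In this section $X$ and $d$ are as in Theorem~\ref{th:volume}, and $L=-K_X$, $M=dL$. We extend $k$ so that it is uncountable. Call an integral curve $C$ \emph{short at} a point $x\in C$ if $MC\le7\mult_xC$. The system $|(d-1)L|$ is not birational, also when $d=1$. By Theorem~\ref{in:sections}(a), there is therefore a short curve at every smooth point.

\subsection{Removing fixed primes}
Let $X_0$ be a dense smooth open set on which the coordinates of Theorem~\ref{in:sections}(b) are \'etale and $u$ is a unit. For a linear system $\cL\subset|jL|$ put $\deg\cL=j/d$. Let $\cL^{[a]}$ be spanned by the sections $u^{2a}\partial s$, with $s$ in $\cL$ and $\partial$ a Hasse derivative of order at most $a$. For $y\in X_0$, Taylor expansion gives
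\begin{equation}\label{eq:diff}
 \begin{gathered}
 \deg\cL^{[a]}\le\deg\cL+14a,\qquad \mult_y\cL^{[a]}\ge\mult_y\cL-a,\\
 y\in\Bs\cL^{[a]}\iff\mult_y\cL>a .
 \end{gathered}
\end{equation}

\begin{lemma}\label{lem:fixed}
For each integer $\lambda\ge1$ there is $\sigma$, depending only on $\lambda$, with the following property. Suppose $M^3>\sigma$, and let $x\in X_0$ be a point such that $M^2S>\sigma$ for all prime divisors $S\ni x$. Then some system $\cL$ without fixed primes through $x$ has multiplicity at least $\lambda\deg\cL$ along every curve which is short at $x$.
\end{lemma}
\begin{proof}
We first record that, for a prime divisor $S$,
\begin{equation}\label{eq:drop}
 \vol(M-S)\le\max\{0,\ M^3-M^2S\}.
\end{equation}
Pass to a resolution and replace $S$ by its strict transform. If $M-S$ is big, Fujita approximation \cite{Tak} writes its pullback to a higher model as $A+E$, with $A$ ample, $E\ge0$ and $A^3$ arbitrarily close to the volume. Then $A^3\le AM^2\le(M-S)M^2$.

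Put $t=1485\lambda+107$ and $\sigma=t^3$. For divisible $m$ let $\mathcal V_m\subset|mM|$ consist of the members of multiplicity at least $tm$ at $x$. Its dimension is at least $(M^3-t^3)m^3/6-O(m^2)$. Fix a member of one $\mathcal V_{m_0}$, and let $S_1,\dots,S_l$ be its components through $x$. For $m_0\mid m$, every fixed prime of $\mathcal V_m$ through $x$ is one of the $S_j$. Since $M^2S_j>t^3$, inequality \eqref{eq:drop} gives $\dim|m(M-S_j)|<\dim\mathcal V_m$ for all $j$ once $m$ is large. Hence $\mathcal V_m$ has multiplicity less than $m$ along every prime through $x$.

Set $\cL=\mathcal V_m^{[m]}$. By \eqref{eq:diff} it has no fixed prime through $x$, its degree is at most $15m$, and $\mult_x\cL\ge(t-1)m$. For $a=15\lambda m$ the choice of $t$ gives
\[
 \mult_x\cL^{[a]}\ge(t-1)m-a>7(15m+14a)\ge7\deg\cL^{[a]} .
\]
So a curve which is short at $x$ lies in $\Bs\cL^{[a]}$. By \eqref{eq:diff}, the multiplicity of $\cL$ along it exceeds $a\ge\lambda\deg\cL$.
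\end{proof}

\subsection{From short curves to a pencil}
If no surface of bounded degree moves, the short curves are the fibres of a rational map. Two of them then give a disconnected non-klt locus.

\begin{proposition}\label{pr:curves}
There is $\sigma=\sigma(\eps)$ such that, if $M^3>\sigma$, then $X$ contains a prime divisor $S$ with $h^0(X,S)\ge2$ and $M^2S\le\sigma$.
\end{proposition}
\begin{proof}
Take $\sigma$ from Lemma~\ref{lem:fixed} for an integer $\lambda>32/\eps$, and suppose there is no such $S$. A resolution of $X$ is rationally chain connected \cite[Theorem~4.8 and Proposition~4.11]{GNT}, so its Albanese variety is trivial. Hence the class group of $X$ is countable, and only countably many primes have $h^0=1$. Let $X^*\subset X_0$ be the complement of their union. Lemma~\ref{lem:fixed} gives a system $\cL_x$ for each $x\in X^*$.

\emph{The fibration.} Let $C$ be short at $x\in X^*$. Since no fixed prime passes through $x$, the curve $C$ is an irreducible component of $\Bs\cL_x$. All but countably many points $y\in C$ are smooth on $C$, belong to $X^*$, and lie on no other component of $\Bs\cL_x$. As $\mult_y\cL_x>7\deg\cL_x$, a curve which is short at such a point lies in $\Bs\cL_x$ and so equals $C$. There is a short curve at $y$, so $MC\le7$. Moreover $C$ is the only curve of $M$-degree at most seven through $y$.

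Curves of $M$-degree at most seven thus cover $X^*$. Some integral locally closed subscheme $T$ of the Hilbert scheme therefore parametrizes such curves and has dominant universal family $\mathcal C\to X$. The points $y$ above can be chosen in any given dense open set, so the general fibre of $\mathcal C\to X$ is one point. Hence $T$ is a surface and $k(\mathcal C)/k(X)$ is purely inseparable. A Frobenius power of $\mathcal C\to T$ then descends to a dominant rational map from $X$ to a projective surface $Z$.

Resolve it by a log resolution $\pi:Y\to X$, with morphism $h:Y\to Z$. Write $\Sigma=\Exc(\pi)$ and $K_Y+\Lambda=\pi^*K_X$, so that $\Lambda\le(1-\eps)\Sigma$. Over a dense open set $Z_0$ the reduced fibres $C_z$ are the strict transforms of members of $\mathcal C$. Let $Z^*\subset Z_0$ be the complement of countably many proper closed subsets, chosen so that $\pi(C_z)$ meets $X^*$ for $z\in Z^*$. For such $z$ put $\cL_z=\cL_x$ for some $x\in\pi(C_z)\cap X^*$, and consider the closed set
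\[
 R_z=\{z'\in Z_0\mid\pi(C_{z'})\subset\Bs\cL_z\}.
\]
The point $z$ is isolated in $R_z$. Indeed, the fibres over a curve of $R_z$ through $z$ would sweep out a fixed prime through $x$.

\emph{Two non-klt fibres.} Take $z_1,z_2\in Z^*$ with $z_1\notin R_{z_2}$. Put $Z'=Z_0\setminus(R_{z_1}\cup R_{z_2})$ and $w_i=\deg\cL_{z_i}$. For general members $D_{ij}\in\cL_{z_i}$ set
\[
 \Delta_i=\frac{2}{\lambda w_il}\sum_{j=1}^lD_{ij},\qquad
 \Delta=\Delta_1+\Delta_2\simq\frac4\lambda M .
\]
Since $\Delta_i$ has multiplicity at least two along $\pi(C_{z_i})$, both fibres $C_{z_i}$ lie in the set $\cN_Y$ of Lemma~\ref{lem:conn}.

For $z\in Z'$, containing $\pi(C_z)$ is a nontrivial linear condition on $\cL_{z_i}$. As $\dim Z'=2$, no such curve lies in three of the $D_{ij}$ with $i$ fixed. At a point of $C_z$, each $\pi^*D_{ij}$ not containing $C_z$ has multiplicity at most $\pi^*D_{ij}\cdot C_z\le7w_i$. The others, at most two, have multiplicity bounded independently of $l$. For large $l$ the multiplicity of $\pi^*\Delta$ is therefore at most $32/\lambda<\eps$ at every point over $Z'$. Averaging $\Sigma$ and $\pi^*\Delta/\eps$ shows that $\cN_Y$ misses $h^{-1}(Z')$. Thus
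\begin{equation}\label{eq:isolated}
 C_{z_1}\text{ is a connected component of }\cN_Y,\qquad C_{z_2}\subset\cN_Y .
\end{equation}

\emph{The contradiction.} Suppose a component of $\Sigma$ dominates $Z$. It is generically finite over $Z$ and is covered by $\pi$-contracted curves. Such a curve $\Gamma$ through a very general point maps onto a curve containing a point $z_2\in Z^*$. A very general $z_1\in h(\Gamma)$ lies in $Z^*\setminus R_{z_2}$. Then $C_{z_1}$ and $C_{z_2}$ both meet the fibre over the point $\pi(\Gamma)$, and \eqref{eq:isolated} contradicts the first assertion of Lemma~\ref{lem:conn}.

So a general $C_z$ misses $\Sigma$, and its image lies in the smooth locus of $X$. Its $L$-degree is then a positive integer, which forces $d\le7$. Now $-(K_X+\Delta)\simq(1-4d/\lambda)L$ is ample, and \eqref{eq:isolated} contradicts the second assertion of Lemma~\ref{lem:conn}.
\end{proof}

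\begin{corollary}\label{cor:volume}
The volumes $(-K_X)^3$ of $\eps$-lc Fano threefolds in characteristic $p>5$ are bounded above.
\end{corollary}
\begin{proof}
By Theorem~\ref{in:sections}(c) we may decrease $\eps$ and assume $X$ is $\Q$-factorial of Picard number one. If $L^3>\sigma$, Proposition~\ref{pr:curves} gives a moving prime $S\equiv sL$ with $s\le\sigma/L^3$. Apply Theorem~\ref{in:sections}(d).
\end{proof}

\subsection{The generic surface of the pencil}
Connectedness makes each base curve of the pencil a non-klt centre of a small divisor. Proposition~\ref{pr:small} excludes this.

\begin{proof}[Proof of Theorem~\ref{th:volume}]
Take $\sigma$ from Proposition~\ref{pr:curves}, $\tau$ from Proposition~\ref{pr:small} with $\delta=\sigma$, and $\iota=\iota(\eps)$ from Theorem~\ref{in:low}(a). By Corollary~\ref{cor:volume}, it suffices to show that
\[
 M^3>14\sigma/\tau,\qquad d>2/\tau,\qquad d^2>\iota^2\sigma
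\]
cannot all hold. Suppose they do, and let $S$ be given by Proposition~\ref{pr:curves}. A nonconstant section of $S$ defines a rational map to $\PP^1$. Let $X\dashrightarrow Z$ be its Stein factorization and $\pi_0:Y_0\to X$ the normalized graph, which is finite over $X\times Z$. Take a log resolution $\pi:Y\to X$ which dominates $Y_0$ and on which $|M|$ has free moving part $H$. Define $\Sigma$ and $\Lambda$ as before, and write $M$ also for its pullbacks. The polar divisor of the function on $Y$ is the transform of $S$ plus exceptional primes. So the generic fibre $G$ of $Y\to Z$ satisfies $(M|_G)^2\le M^2S\le\sigma$.

Put $\theta=\tau/2$ and let $G_1,G_2\subset Y$ be the fibres over general points $z_1,z_2$. Since $\theta M^3>6\sigma$, the divisor $\theta M-G_1-G_2$ is big by Siu's inequality \cite[Theorem~2.2.15]{Laz}. Choose $0\le\Delta\simq\theta M$ on $X$ with $\pi^*\Delta\ge G_1+G_2$. The set $\cN_{Y_0}$ contains the fibres over $z_1$ and $z_2$.

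We claim that every $\pi_0$-exceptional prime $E$ dominating $Z$ has $A_{X,\Delta}(E)\le0$. By finiteness, $\pi_0(E)$ is a curve and $E$ maps onto $\pi_0(E)\times Z$. For general $x\in\pi_0(E)$ there is a point $y\in E$ over $(x,z_1)$ on no other component of $\Exc(\pi_0)$. The connected set $\cN_{Y_0}\cap\pi_0^{-1}(x)$ contains $y$ and a point over $z_2$. It therefore contains a curve through $y$, and this curve lies in $E$. Varying $x$ gives $E\subset\cN_{Y_0}$, as claimed.

The other horizontal components of $\Sigma$ are exceptional over $Y_0$, so they have $M$-degree zero on $G$. The claim therefore gives, on $G$,
\[
 (K_Y+\Sigma)M\le(K_Y+\Lambda+\pi^*\Delta)M=(\theta-1/d)M^2\le\sigma .
\]
Take any effective $\Xi\simq L$ and put $T=\pi^*(\Delta+\Xi)\simq(\theta+1/d)M$. Then $\theta+1/d<\tau$, and $K_Y+\Lambda+T\simq\theta M$ is nef. By Proposition~\ref{pr:small}, every horizontal prime has positive log discrepancy for $(X,\Delta)$. Hence no $\pi_0$-exceptional prime is horizontal.

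The generic fibre $G_0$ of $Y_0\to Z$ thus has $K_{G_0}=\pi_0^*K_X|_{G_0}$. It is $\eps$-lc, and $-K_{G_0}$ is ample by finiteness over $X\times Z$. Theorem~\ref{in:low}(a) gives $\sigma\ge d^2K_{G_0}^2\ge d^2/\iota^2$, a contradiction.
\end{proof}

\section{Boundedness and rounding of coefficients}

\subsection{Weak log Fano threefolds}
When $d$ is large, a member of $|-dK_X|$ already gives a klt completion. When $d$ is small, we find a complement of bounded index.

\begin{proof}[Proof of Theorem~\ref{th:bab}]
By Theorem~\ref{in:families}(c) it suffices to bound the $\eps$-lc Fano threefolds $X$. Let $U=U(\eps)$ and take $\tau$ from Proposition~\ref{pr:small} with $\delta=U$. Choose $D\in|-dK_X|$ and put $\Omega=D/d$.

Suppose $d\ge1/\tau$. Take a log resolution $\pi:Y\to X$ resolving $|D|$, and define $\Sigma,\Lambda,H,M$ as above. We have $M^3\le U$, $(K_Y+\Sigma)M^2<0$ and $K_Y+\Lambda+\pi^*\Omega\simq0$. Proposition~\ref{pr:small}, over a point, shows that $(X,\Omega)$ is $\eps/2$-lc. Since $\vol(K_X+\Supp\Omega)\le\vol(K_X+D)\le U$, Theorem~\ref{in:families}(a) bounds these $X$.

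Suppose $d<1/\tau$. If $(X,\Omega)$ is lc, then $\Omega$ is a $d$-complement. Otherwise Theorem~\ref{th:nonlc} gives a complement of $(X,0)$ of absolute index. In both cases Theorem~\ref{in:families}(b) applies.
\end{proof}

\begin{corollary}\label{cor:section}
Fix $\eps>0$ and an integer $q>0$. Let $X$ be a $\Q$-factorial threefold as in Theorem~\ref{th:bab}, and let $(X,B)$ be lc with $qB$ integral and $N$ nef. Then $(X,B)$ has an $n$-completion for some $n=n(\eps,q)$.
\end{corollary}
\begin{proof}
Use the family of Theorem~\ref{in:families}(c), with a relatively very ample divisor $H$. The genus formula for a general curve section gives $BH^2\le-K_XH^2\le2H^3+2$. After a base change of finite type we may therefore mark the components of $B$ and fix their coefficients. Apply Theorem~\ref{in:families}(d) to the klt pairs $(X,0)$ and $(X,B/2)$. We obtain finitely many integral strata, in each of which our pairs are dense and a fixed multiple of $N$ is the restriction of a line bundle. This bundle is nef on the geometric generic fibre, because a negative curve would spread to a dense open set. That fibre is of Fano type, so a positive power of the bundle has a section there. By semicontinuity the same power has a section on every fibre of the stratum.
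\end{proof}

\subsection{Rounding}
Boundedness allows us to increase any coefficients slightly. This extends \cite[Proposition~3.23]{J}, where the floor is nonempty and coefficients are rounded to one.

\begin{proposition}\label{pr:round}
For a DCC set $I\subset[0,1]\cap\Q$ there is $\eta(I)\in(0,1)$ with the following property. Let $X$ be a $\Q$-factorial threefold of Fano type, and let $(X,B)$ have an lc completion. Suppose $\coeff\Theta\subset I$ and $(1-\eta)\Theta\le B\le\Theta$. Then the $-(K_X+\Theta)$-MMP ends in an lc pair $(W,\Theta_W)$ with $-(K_W+\Theta_W)$ nef.
\end{proposition}
\begin{proof}
Take $\eta<\eta_0$ rational, with $\eta_0$ as in Theorem~\ref{in:acc}. The lc completion stays crepant along the program, so $(W,\Theta_W)$ is lc by part (a) of that theorem. Suppose the output is a Mori fibre space $W\to T$. Then $K_W+\Theta_W$ is relatively ample, while $-(K_W+(1-\eta)\Theta_W)$ is $\Q$-linearly effective. Hence $K_W+(1-u)\Theta_W\equiv_T0$ for a rational $0<u\le\eta$. Part (b), applied to the generic fibre, shows that $T$ is a point.

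If no $\eta$ works, we obtain such outputs $(W_i,\Theta_i)$ with $u_i$ strictly decreasing to zero. The pairs $(W_i,(1-u_i)\Theta_i)$ are klt with numerically trivial log divisor, hence exceptional, and their coefficients lie in one DCC set. By part (c) the Fano threefolds $W_i$ are $e$-lc for a fixed $e$, so they are bounded. Passing to a subsequence, there are very ample divisors $H_i$ with $-K_{W_i}H_i^2=m$ constant. Then $\Theta_iH_i^2=m/(1-u_i)$ is strictly decreasing. This is impossible, since finite sums of elements of $I$ satisfy the DCC.
\end{proof}

\section{Complements when every completion is lc}\label{s:lc}

\subsection{Sections on boundary surfaces}
A component of the floor need not be of Fano type. Two further kinds of surfaces will occur.

\begin{lemma}\label{lem:index}
For a DCC set $I\subset[0,1]\cap\Q$ there is $n$ such that $n(K_S+\Theta)\sim0$ for every lc surface pair in characteristic $p>5$ with $K_S+\Theta\equiv0$ and $\coeff\Theta\subset I$.
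\end{lemma}
\begin{proof}
The proofs of \cite[Theorems~3.3 and~3.5]{J} reduce this, for all $p>5$, to the following statement. Let $g:S\to C$ be a $\PP^1$-bundle over a curve of positive genus, with $q\Theta$ integral. Then $q(2q)!(K_S+\Theta)\sim0$. This is \cite[Lemma~3.2]{J} for $p>2q$. We follow its proof and add the inseparable case.

Write $\cO_S(q(K_S+\Theta))=g^*\mathcal M$. By taking norms, it suffices to trivialize $\mathcal M$ on a cover of degree dividing $(2q)!$. The horizontal components of $\Theta$ have total degree at most $2q$ over $C$. For one of them, $H$, with coefficient $b$, adjunction gives
\[
 (1-b)H^2=2p_a(H)-2+(\Theta-bH)H\ge0 .
\]
If $b=1$, then $H$ is a smooth elliptic curve disjoint from the other components, and $\mathcal M$ is trivial on $H$. If every such $b$ is less than one, then $\Theta^2=K_S^2=8(1-g(C))$ forces $C$ to be elliptic and the components of $\Theta$ to be disjoint smooth elliptic curves of square zero.

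Suppose some $H\to C$ is inseparable. Its differential vanishes, so the surjection $T_S|_H\to g^*T_C|_H\simeq\cO_H$ trivializes the normal bundle of $H$. Hence $\mathcal M$ is again trivial on $H$. Otherwise all components are \'etale over $C$, of total degree at least three. An \'etale cover of degree dividing $(2q)!$ splits them into disjoint sections. The pair becomes a product there, so $\mathcal M$ becomes trivial.
\end{proof}

\begin{lemma}\label{lem:elliptic}
Fix a finite set $R\subset[0,1]\cap\Q$. Let $(S,\Theta)$ be a klt surface pair with $\coeff\Theta\subset\Phi(R)$, and let $S\to C$ be an elliptic fibration. If $-(K_S+\Theta)$ is $\Q$-linearly the pullback of an ample divisor on $C$, then $(S,\Theta)$ has an $n$-completion for some $n=n(R)$.
\end{lemma}
\begin{proof}
The boundary is vertical. Take the minimal resolution and contract to the relatively minimal model $g:S_0\to C$. The crepant boundary on $S_0$ is effective and numerically trivial over $C$, so it has the form $\Theta_0=\sum c_zg^*z$ with $c_z\ge0$. Thus $-K_{S_0}$ is numerically a positive multiple of a fibre. So $S_0$ is birationally ruled with $K_{S_0}^2=0$, which gives $h^1(\cO_{S_0})\le1$ and $\chi(\cO_{S_0})\ge0$.

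Write $g^*z=m_zF_z$ with $F_z$ primitive. By Bombieri and Mumford \cite[Theorem~2, Proposition~4 and its Corollary]{BoM},
\[
 K_{S_0}\sim g^*D+\sum a_zF_z ,\qquad 0\le a_z<m_z,
\]
where $D$ is integral of degree at least $2g(C)-2+\chi(\cO_{S_0})$. Moreover, as $h^1(\cO_{S_0})\le1$, we have $a_z=m_z-1-\nu_z$ with $\nu_z$ zero or a divisor of $m_z$. Put $\beta_z=a_z/m_z+c_z\ge0$. Then $K_{S_0}+\Theta_0\sim g^*(D+\sum\beta_zz)$. The divisor on $C$ has negative degree, so $C=\PP^1$ and $\sum\beta_z<-\deg D\le2$.

Let $\lambda_z=\lct(S_0,0;F_z)$. By Kodaira's list of fibres, $12\lambda_z\in\Z$. Since the pair is klt, $t_z=\lambda_z/m_z-c_z$ is positive. If $E$ is a component of the fibre of $S$ over $z$, with coefficient $b$ in $\Theta$, then
\[
 1-b=A_{S_0,\lambda_zF_z}(E)+t_z\ord_E(g^*z).
\]
The first term on the right lies in $\frac1{12}\Z_{\ge0}$. When it is nonzero, only finitely many $b\in\Phi(R)$ are possible. Hence $t_z$ lies in $\mathcal A=\{0\}\cup\{r/m\mid r\in R',\ m\in\Z_{>0}\}$ for a finite rational set $R'$ depending only on $R$. Enlarging $R'$, we find that
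\[
 \beta_z=1-\frac{1-\lambda_z}{m_z}-\frac{\nu_z}{m_z}-t_z
\]
lies in $\mathcal B=[0,1]\cap(1-\mathcal A-\mathcal A-\mathcal A)$. This is a compact DCC set of rational numbers.

In particular at most $l=l(R)$ of the $\beta_z$ are nonzero. The vectors in $\mathcal B^l$ with sum at most $-\deg D$ form a compact set. By the DCC, each of them is a coordinatewise upper bound for one of its neighbourhoods in that set. So finitely many of these vectors dominate all the others; let $n$ clear their denominators. We can then raise the $\beta_z$ to numbers $\beta'_z\in\frac1n\Z$ with sum $-\deg D$. Since $n(D+\sum\beta'_zz)$ is principal on $\PP^1$, adding the pullback of $\sum(\beta'_z-\beta_z)z$ to $\Theta$ gives an $n$-completion.
\end{proof}

\subsection{Descent by the norm}
A section on a horizontal boundary surface comes from a finite cover of the base. Its norm is a section on the threefold, and we only need to bound the degree of the cover.

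\begin{lemma}\label{lem:norm}
Fix a finite set $J\subset[0,1]\cap\Q$. There is an integer $e=e(J)>0$ with the following property. Let $(X,B)$ be a $\Q$-factorial dlt threefold pair with $X$ of Fano type and $\coeff B\subset J$. Let $g:X\to T$ be a contraction onto a curve or surface, such that $N$ is $\Q$-linearly a pullback from $T$ and $F=\floor B$ dominates $T$. Then some component $S$ of $F$ dominating $T$, with different $B_S$, satisfies the following. If $(S,B_S)$ has an $n$-completion, then $(X,B)$ has an $en$-completion.
\end{lemma}
\begin{proof}
For a horizontal component $S$ let $\gamma:T'\to T$ be the finite part of the Stein factorization of $S\to T$. We first find $q=q(J)$ such that $qN$ is integral and principal on the generic fibre, and $S$ such that $\deg\gamma$ is bounded.

If $T$ is a surface, the generic fibre has genus zero and $B$ has degree two on it. Any $q$ clearing $J$ works, and $\deg\gamma\le2$.

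If $T$ is a curve, Theorem~\ref{in:low}(c) gives $q$, since a relative complement equals $B$ on the generic fibre. Over the generic point, the positive log discrepancies of $(X,B)$ are therefore at least $1/q$. An lc place of this dlt pair has log discrepancy at least one for $(X,B-F)$. So $(X,B-F)$ is $1/q$-lc over the generic point. Its MMP over $T$ ends in a Mori fibre space $X_1\to T_1$ on which some component $S$ of $F$ is relatively ample. If $T_1$ is a surface, then $S$ has degree at most two over it. As $k(T_1)/k(T)$ is a regular extension, $\deg\gamma\le2$. If $T_1=T$, the generic fibre $G$ is a $1/q$-lc del Pezzo surface. Since $\deg\gamma$ divides the degree of any line bundle on $S|_G$, Theorem~\ref{in:low}(a) gives
\[
 \deg\gamma\le-\iota K_G\cdot S|_G\le\iota K_G^2\le\iota v .
\]

Choose $K_X$ so that $S$ is not a component of $N$. There is a function $\varphi$ with $qN+\divi\varphi$ vertical. A function with vertical divisor comes from $T$, so $qN+\divi\varphi=g^*A$ for a $\Q$-Cartier divisor $A$. By adjunction,
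\[
 -q(K_S+B_S)+\divi(\varphi|_S)=(g|_S)^*A .
\]
An $n$-completion on $S$ therefore gives $\psi\in k(S)^*$ with $\divi\psi+n(g|_S)^*A\ge0$. This function has no poles on the generic fibre, so it lies in $k(T')$, and $\divi_{T'}\psi+n\gamma^*A\ge0$. Pushing forward gives $\divi(\operatorname{Nm}\psi)+n(\deg\gamma)A\ge0$. The pullback to $X$ is an effective divisor linearly equivalent to $qn(\deg\gamma)N$.
\end{proof}

\begin{theorem}\label{th:lc}
Fix a finite set $J\subset[0,1]\cap\Q$. Let $(X,B)$ be a non-klt lc threefold pair with $X$ of Fano type, $\coeff B\subset J$ and $N$ nef. If every completion is lc, then $(X,B)$ has a complement of index depending only on $J$.
\end{theorem}
\begin{proof}
It suffices to find an $n$-completion with $n$ bounded. Add $1$ to $J$ and pass to a $\Q$-factorial dlt modification, with floor $F\ne0$. The differents on the components of $F$ have coefficients in a fixed set $\Phi(R)$ \cite[Theorem~3.1]{Fib}. Let $X\to Z$ be the contraction defined by $N$. Every lc centre dominates $Z$. Otherwise a representative of $N$ pulled back from a divisor through its image would give a non-lc completion. In particular $\dim Z\le2$.

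Suppose $\dim Z>0$, and take $S$ from Lemma~\ref{lem:norm} with $T=Z$. It suffices to find a completion of bounded index on $(S,B_S)$. The lc centres of this dlt surface are lc centres of $(X,B)$, so they dominate $Z$. If $\dim Z=2$, the pair $(S,B_S)$ is therefore klt, and $N|_S$ is nef and big. Then $S$ is of Fano type and Theorem~\ref{in:low}(b) applies.

If $\dim Z=1$, the pair $(S,B_S)$ is plt with horizontal floor. Let $S\to C$ be the Stein factorization, so that $N|_S$ is the pullback of an ample divisor on $C$. The generic fibre has genus zero or one. In genus one $B_S$ is vertical, so the pair is klt and Lemma~\ref{lem:elliptic} applies. In genus zero $B_S$ has positive degree on the generic fibre. Write $B_S\sim_{\Q,C}A+E$, where $A$ is ample and $E\ge0$ contains no component of the floor. For small $t>0$ the boundary $(1-t)B_S+tE$ is klt and has ample negative log divisor. So $S$ is of Fano type, and Theorem~\ref{in:low}(b) applies again.

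Finally suppose $N\simq0$, and let $\eta=\eta(J)$. No divisor $E$ has log discrepancy $a\in(0,\eta)$ for $(X,B)$. Otherwise extract $E$ and raise its coefficient to one. By Proposition~\ref{pr:round}, the divisor $-aE$ would be pseudo-effective. As in Lemma~\ref{lem:norm}, it follows that $(X,B-F)$ is $\eta$-lc. Its MMP is crepant for $K_X+B$ and ends in a Mori fibre space $W\to T$, where $W$ is $\eta$-lc and $F_W$ is relatively ample. If $T$ is a point, then $W$ is Fano and we use Corollary~\ref{cor:section}. Otherwise apply Lemma~\ref{lem:norm} to a dlt modification of $(W,B_W)$ over $T$, and Lemma~\ref{lem:index} to the resulting surface.
\end{proof}

\subsection{Bounded complements}
We now combine the three cases.

\begin{proof}[Proof of Theorem~\ref{th:comp}]
Add $0$ and $1$ to $I$ and let $\eta=\eta(I)$. By the DCC, the set $I\setminus\{0\}$ is compact, and $I\cap((1-\eta)b,b]$ is a neighbourhood of each of its points $b$. So there is a finite set $J\subset I$ containing $0$ and $1$ such that every $b\in I$ satisfies $(1-\eta)b'\le b\le b'$ for some $b'\in J$. Take a small $\Q$-factorialization, round the coefficients up to $J$, and apply Proposition~\ref{pr:round}. The output dominates $(X,B)$. We may thus assume that $X$ is $\Q$-factorial and $\coeff B\subset J$.

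Suppose $(X,B)$ is exceptional. By Theorem~\ref{in:acc}(c) it has an $e$-lc completion $\Omega$, which is big. Write $\Omega\simq A+E$ with $A$ ample and $E\ge0$. For small $t>0$, the boundary $(1-t)\Omega+tE$ is $e/2$-lc and has ample negative log divisor. Corollary~\ref{cor:section} gives a completion of bounded index, and it is klt.

If $(X,B)$ is not exceptional, Lemma~\ref{lem:extract} lets us assume $\floor B\ne0$. Then Theorem~\ref{th:nonlc} applies if some completion is not lc, and Theorem~\ref{th:lc} applies otherwise. Let $n(I)$ be a common multiple of the three indices. If the original pair is exceptional, its complement is klt because it is a completion.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABL} E.~Arvidsson, F.~Bernasconi and J.~Lacini, \emph{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. 158 (2022).
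\bibitem{Bad} L.~B\u{a}descu, \emph{Algebraic surfaces}, Springer, 2001.
\bibitem{Bern} F.~Bernasconi, \emph{On the base point free theorem for klt threefolds in large characteristic}, arXiv:1907.10396.
\bibitem{BM} F.~Bernasconi and G.~Martin, \emph{Bounding geometrically integral del Pezzo surfaces}, Forum Math. Sigma 12 (2024), e81.
\bibitem{Bpos} C.~Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{Bcomp} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).
\bibitem{Bbab} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
\bibitem{BW} C.~Birkar and J.~Waldron, \emph{Existence of Mori fibre spaces for 3-folds in char $p$}, Adv. Math. 313 (2017).
\bibitem{BoM} E.~Bombieri and D.~Mumford, \emph{Enriques' classification of surfaces in char.~$p$, II}, in Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 23--42.
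\bibitem{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008) and 321 (2009).
\bibitem{vdDS} L.~van den Dries and K.~Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984).
\bibitem{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem{FM} S.~Filipazzi and J.~Moraga, \emph{Strong $(\delta,n)$-complements for semi-stable morphisms}, Doc. Math. 25 (2020).
\bibitem{FW} S.~Filipazzi and J.~Waldron, \emph{Connectedness principle for 3-folds in characteristic $p>5$}, arXiv:2010.08414.
\bibitem{GNT} Y.~Gongyo, Y.~Nakamura and H.~Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. 21 (2019).
\bibitem{HMX} C.~Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).
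\bibitem{J} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.
\bibitem{Fib} X.~Jiang, \emph{Boundedness of complements for fibered Fano threefolds in positive characteristic}, arXiv:2506.00553, revised version.
\bibitem{KT} T.~Kawakami and H.~Tanaka, \emph{Mumford vanishing for threefolds in positive characteristic}, arXiv:2604.13823.
\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem{Lip} J.~Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).
\bibitem{Liu} J.~Liu, \emph{Boundedness of Fano threefolds in large characteristic I--III}, preprints, 2026, as cited in \cite{J}.
\bibitem{Mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.
\bibitem{McK} J.~McKernan, \emph{Boundedness of log terminal Fano pairs of bounded index}, preprint, 2002.
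\bibitem{NT} Y.~Nakamura and H.~Tanaka, \emph{A Witt Nadel vanishing theorem for threefolds}, Compos. Math. 156 (2020).
\bibitem{Sato} K.~Sato, \emph{Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic}, preprint, 2024.
\bibitem{Tak} S.~Takagi, \emph{Fujita's approximation theorem in positive characteristics}, J. Math. Kyoto Univ. 47 (2007).
\bibitem{Tan} H.~Tanaka, \emph{Semiample perturbations for log canonical varieties over an $F$-finite field containing an infinite perfect field}, Internat. J. Math. 28 (2017).
\bibitem{Wlc} J.~Waldron, \emph{The LMMP for log canonical 3-folds in characteristic $p>5$}, Nagoya Math. J. 230 (2018).
\end{thebibliography}
\end{document}
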